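\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Gaussian free field on an arbitrary graph]{Geometry of the Gibbs measure for the Gaussian free field on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

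\begin{abstract}
We study the Gibbs measure of the Gaussian free field on an arbitrary finite weighted graph. Firstly, we compute the free energy by a variational formula of Parisi type that involves only the Green function, with an error that is uniform over all graphs. At zero temperature, this is a majorizing measure theorem for free fields with an asymptotically exact constant. It gives the cover time of any graph to first order whenever that time is concentrated. Secondly, we determine the two-overlap distribution and prove the extended Ghirlanda-Guerra identities, with a vertex-dependent order parameter, at every temperature and without perturbation. As a corollary, the Gibbs measure is asymptotically ultrametric on every graph. It converges to a Ruelle probability cascade when the order parameter has a limit that does not depend on the vertex.
\end{abstract}

\maketitle

\section{The model}\label{sec:model}

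A \emph{network} is a finite connected graph with vertex set $V\cup\{o\}$, where $V\neq\emptyset$ and $o\notin V$ is the root, together with a conductance $c_e>0$ on each edge $e$. Dirichlet boundary conditions and killing are obtained by wiring to $o$. The Green function $G(x,y)$ is the voltage at $y$ when a unit current enters at $x$ and $o$ is grounded. It is symmetric, and the maximum principle gives $0\le G(x,y)\le G(x,x)$. We write
\[
D_x:=G(x,x),\qquad D:=\max_{x\in V}D_x .
\]

\begin{definition}
The \emph{Gaussian free field} (GFF) on the network is the centered Gaussian vector $(\phi_x)_{x\in V}$ with covariance $G$. Given $\beta>0$ and a probability measure $\rho$ on $V$ with full support, its partition function and \emph{Gibbs measure} are
\[
Z:=\sum_{x\in V}\rho(x)e^{\beta\phi_x},\qquad \mathcal G(\{x\}):=\frac{\rho(x)e^{\beta\phi_x}}{Z}.
\]
\end{definition}

The \emph{replicas} $v^1,v^2,\dots$ are independent samples from $\mathcal G$, and $\la\cdot\ra$ is the average over them. Their \emph{overlaps} are
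\[
R_{l,l'}:=G(v^l,v^{l'})/D\in[0,1].
\]
Our only large parameter is
\[
T:=\beta^2D .
\]
We assume nothing about the degrees, the conductances, the number of vertices or $\rho$.

The restriction of a GFF to a subset of $V$ is the GFF of the reduced network. The model therefore contains:
\begin{itemize}
\item the random energy model, the generalized random energy model (GREM) \cite{CCP,BK1}, and Gaussian branching random walks on arbitrary trees;
\item the lattice GFF in any dimension, on any finite domain, with or without mass;
\item free fields on fractals, on percolation clusters and on networks with long-range edges.
\end{itemize}

\section{Motivation}\label{sec:motivation}

The Gibbs measure of the GREM converges to a Ruelle probability cascade \cite{Ruelle,BK1}. The same limit appears in models that have no exact tree structure. Arguin and Zindy \cite{AZ} found it for the two-dimensional GFF, and Biskup and Louidor \cite{BL} described the extremes of that field completely. Ouimet \cite{Ouimet} obtained cascades with several levels for the scale-inhomogeneous GFF of \cite{AO}, whose extremes were studied further in \cite{FH}. All these proofs read an approximate tree off the geometry of $\mathbb Z^2$.

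Ouimet asks why the Ghirlanda-Guerra identities \cite{GG} hold in so many models, and suggests that ultrametricity should extend to a large class of non-hierarchical ones. Some assumption is needed, since ultrametricity fails for the sum of two independent random energy models on a product space; see \cite{BoK}. We show that the Markov property is enough, with no geometric input at all.

The reason is that the Cameron-Martin space of a free field is stable under truncation. This has two effects.
\begin{itemize}
\item The function $G(x,\cdot)\wedge q$ serves as the \emph{ancestor of $x$ at level $q$}. Pairing it with the field gives a Brownian motion in $q$, which plays the role of the harmonic averages over concentric boxes in \cite{AO,Ouimet}. These ancestors do not form a tree. However, on every network, the vertices $x$ with $G(x,y)\geq q$ have a bounded number of essentially different ancestors at level $q$ (Lemma \ref{lem:cover}).
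\item Every smooth function of $G(x,\cdot)$ is an admissible direction for Gaussian integration by parts. This yields the identities for all functions of the overlap. In mean-field spin glasses, these are usually obtained by adding a perturbation.
\end{itemize}

A second motivation comes from cover times. On a general graph, the cover time is governed by the expected maximum of the GFF \cite{DLP,Ding,Zhai}. That maximum can be approximated by an algorithm \cite{Meka}, and the majorizing measure theorem expresses it through the geometry up to a constant factor. To our knowledge, exact first-order formulas were available only for particular families of graphs, such as trees and lattices \cite{LP,BDG,DPRZ}. Theorem \ref{thm:max} gives a single formula for all graphs.

\section{Structure of the paper}\label{sec:structure}

\noindent\textbf{Section \ref{sec:notation}} defines the ancestors and the variational problem.

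\smallskip\noindent\textbf{Section \ref{sec:previous}} recalls three known theorems. They are not needed for Section \ref{sec:new}.

\smallskip\noindent\textbf{Section \ref{sec:new}} states the main results.
\begin{itemize}
\item Theorems \ref{thm:free} and \ref{thm:max} give the free energy and the maximum. The lower bound is a second moment argument based on Lemma \ref{lem:convex}. The upper bound is a chaining argument based on Lemma \ref{lem:cover}.
\item Theorems \ref{thm:overlap} and \ref{thm:GG} give the two-overlap distribution and the extended Ghirlanda-Guerra identities. They follow from the fact that the two bounds match, and from Gaussian integration by parts.
\end{itemize}

\noindent\textbf{Section \ref{sec:cons}} deduces ultrametricity, convergence to cascades and the cover time formula.

\smallskip\noindent\textbf{Section \ref{sec:proofs}} proves the main results.

\smallskip\noindent\textbf{Appendix \ref{app:cov}} contains the deterministic estimates on the Green function. The Markov property enters only through them. \textbf{Appendix \ref{app:tech}} contains two lemmas on the variational problem.

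\section{Some notations}\label{sec:notation}

The letters $C,c$ denote positive universal constants that may change from line to line. For $\eps\in(0,1/2]$, we write $C_\eps$ for a quantity bounded by $C\eps^{-C}$. Relative entropy is denoted by $\KL$.

As in \cite{Lupu,Zhai}, we replace each edge $e$ by an interval of length $1/c_e$. This gives the \emph{cable system}. Let $\HH$ be the Hilbert space of absolutely continuous functions $f$ on it with $f(o)=0$ and $\int (f')^2<\infty$. Its inner product is $(f,u):=\int f'u'$. For $x\in V$, let $G_x$ be the function $G(x,\cdot)$, extended linearly on the edges. Then
\[
(G_x,f)=f(x),\qquad f\in\HH .
\]
Let $g$ be an isonormal Gaussian process on $\HH$. We take $\phi_x=g(G_x)$, and we set
\[
L(w):=\exp\big(g(w)-\tfrac12\|w\|^2\big),\qquad w\in\HH .
\]
Under $L(w)\,d\PP$, the process $g$ keeps its covariance and $g(f)$ has mean $(w,f)$. The \emph{ancestor of $x$ at level $q\in[0,D_x]$} is
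\[
a_x(q):=G_x\wedge q\in\HH .
\]
By Lemma \ref{lem:anc}, $q\mapsto g(a_x(q))$ is a standard Brownian motion that ends at $\phi_x$.

Let $\mathcal M$ be the set of probability measures on $V$ with full support. For $\mu\in\mathcal M$, the \emph{entropy profile} of $x$ is the non-decreasing, left-continuous step function
\begin{equation}\label{eq:S}
S_x(q):=-\log\mu\{y\in V:G(x,y)\ge q\},\qquad q\in[0,D_x].
\end{equation}
Its greatest convex minorant $\check S_x$ is a non-decreasing polygonal line with $\check S_x(0)=0$. Hence there is a unique non-decreasing, right-continuous step function $\lambda_x\geq 0$ on $[0,D_x)$ such that
\[
\check S_x(q)=\frac12\int_0^q\lambda_x(r)^2\,dr .
\]
One should think of $\lambda_x(q)$ as the inverse temperature at which level $q$ freezes. Define
\begin{equation}\label{eq:FI}
F_x(\mu):=\int_0^{D_x}\Big(\beta(\lambda_x\wedge\beta)-\frac{(\lambda_x\wedge\beta)^2}{2}\Big)dq,\qquad I_x(\mu):=\int_0^{D_x}\lambda_x\,dq .
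\end{equation}
Note that $0\le F_x(\mu)\le \min\{T/2,\,\beta I_x(\mu)\}$. The two variational problems are
\begin{equation}\label{eq:var}
\begin{gathered}
\cP_*:=\inf_{\mu\in\mathcal M}\cP(\mu),\quad\text{where }\ \cP(\mu):=\log\sum_{x\in V}\rho(x)e^{F_x(\mu)},\\
\Gamma:=\inf_{\mu\in\mathcal M}\max_{x\in V}I_x(\mu).
\end{gathered}
\end{equation}
We call $\mu\in\mathcal M$ \emph{self-consistent} if $\mu(x)=\rho(x)e^{F_x(\mu)-\cP(\mu)}$ for all $x$. Such a measure always exists (Lemma \ref{lem:fixed}).

Finally, the \emph{order parameter of $x$} is the probability measure $\zeta_x$ on $[0,D_x/D]$ given by
\begin{equation}\label{eq:zeta}
\zeta_x([0,r]):=\frac{\lambda_x(rD)}{\beta}\wedge1,\qquad 0\le r<D_x/D,
\end{equation}
with the remaining mass placed at $D_x/D$. Like $S_x$ and $\lambda_x$, it depends on $\mu$.

\section{Previous results}\label{sec:previous}

The first theorem is recalled for comparison only. It is due to Fernique \cite{Fernique} and Talagrand \cite{Tal87}.

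\begin{theorem}\label{thm:MM}
Let $(X_x)_{x\in V}$ be a centered Gaussian vector, and let $B(x,r)$ be the balls of the metric $\|X_x-X_y\|_{L^2}$. Then, up to universal multiplicative constants,
\[
\E\max_xX_x\asymp\inf_\mu\max_x\int_0^\infty\sqrt{-\log\mu(B(x,r))}\,dr .
\]
\end{theorem}

The second is due to Zhai \cite[Theorem 1.1]{Zhai}. It refines \cite{DLP,Ding}.

\begin{theorem}\label{thm:Zhai}
Consider a finite connected graph with edge set $E$ and unit conductances. Let $M$ be the expected maximum of its GFF over $V\cup\{o\}$, which does not depend on the choice of the root. Let $R_{\max}$ be the largest effective resistance between two vertices. The cover time $\tau_{\rm cov}$ of the simple random walk, from any starting vertex, satisfies
\[
\PP\Big(\big|\tau_{\rm cov}-|E|M^2\big|\ge|E|\big(\sqrt{tR_{\max}}\,M+tR_{\max}\big)\Big)\le Ce^{-ct},\qquad t\ge C.
\]
\end{theorem}

The third combines the Dovbysh-Sudakov representation with Panchenko's ultrametricity theorem \cite{Pan}; see \cite[Sections 1.5 and 2.4]{PanBook}.

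\begin{theorem}\label{thm:Pan}
Let $(R_{l,l'})_{l,l'\ge1}$ be a symmetric, non-negative definite, weakly exchangeable array with entries in $[0,1]$, and let $\zeta$ be the law of $R_{1,2}$. Suppose that for every $k\ge2$, the conditional law of $R_{1,k+1}$ given $(R_{l,l'})_{l<l'\le k}$ is $\frac1k(\zeta+\sum_{l=2}^k\delta_{R_{1,l}})$. Then $(R_{l,l'})_{l<l'}$ has the law of the overlap array of the Ruelle probability cascade with order parameter $\zeta$.
\end{theorem}

When $\zeta$ has infinite support, the cascade is understood as the limit of finite cascades.

\section{New results}\label{sec:new}

The first main result concerns the free energy. Both $\E\log Z$ and $\cP_*$ lie in $[0,T/2]$, so the relevant scale is $T$.

\begin{theorem}[Free energy]\label{thm:free}
There are universal constants $C,c>0$ such that, for every network, every $\rho$ and every $\beta$ with $T\ge1$,
\[
\big|\E\log Z-\cP_*\big|\le C\,T^{1-c}.
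\]
Moreover, every self-consistent $\mu$ satisfies $\cP(\mu)-\cP_*\le CT^{1-c}$.
\end{theorem}

At zero temperature we obtain a relative error bound. It holds however large the number of vertices is, and however many scales of resistance contribute.

\begin{theorem}[Maximum]\label{thm:max}
There are universal constants $C,c>0$ such that, for every network,
\[
\Big|\E\max_{x\in V}\phi_x-\Gamma\Big|\le C\sqrt D\,\Big(1+\frac{\Gamma}{\sqrt D}\Big)^{1-c}.
\]
In particular, $\E\max_x\phi_x=(1+o(1))\,\Gamma$ along every sequence of networks for which $\E\max_x\phi_x/\sqrt D\to\infty$.
\end{theorem}

\begin{remark}
Every $\mu\in\mathcal M$ certifies bounds on both sides. Letting $\beta\to\infty$ in Propositions \ref{prop:lower} and \ref{prop:upper} gives
\[
(1-\eps)\sum_x\mu(x)I_x(\mu)-C_\eps\sqrt D\le\E\max_x\phi_x\le(1+4\eps)\max_xI_x(\mu)+C_\eps\sqrt D .
\]
\end{remark}

The second main result describes the overlaps. Given $\mu\in\mathcal M$, set
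\begin{equation}\label{eq:Delta}
\Delta(\mu):=T^{-c}+\sqrt{(\cP(\mu)-\cP_*)/T},
\end{equation}
where $c>0$ is a small universal constant. Along a sequence of networks, we say that $\mu$ is \emph{asymptotically optimal} if $\Delta(\mu)\to0$. By Theorem \ref{thm:free}, self-consistent measures are asymptotically optimal as soon as $T\to\infty$.

\begin{theorem}[Two-overlap distribution]\label{thm:overlap}
Let $T\ge1$ and $\mu\in\mathcal M$. For all $\Phi:V\to[-1,1]$ and all $\xi\in C^1([0,1])$ with $|\xi'|\le1$,
\[
\Big|\E\Big\la\Phi(v^1)\Big(\xi(R_{1,2})-\int\xi\,d\zeta_{v^1}\Big)\Big\ra\Big|\le C\Delta(\mu).
\]
\end{theorem}

In words, the law of $R_{1,2}$ given $v^1=x$ is asymptotically $\zeta_x$. This is the case $k=1$ of the next theorem.

\begin{theorem}[Approximate extended Ghirlanda-Guerra identities]\label{thm:GG}
Let $T\ge1$ and $\mu\in\mathcal M$. For all $k\ge1$, all $\Phi:V^k\to[-1,1]$ and all $\xi\in C^1([0,1])$ with $|\xi'|\le1$,
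\[
\Big|\E\Big\la\Phi(v^1,\dots,v^k)\Big(k\,\xi(R_{1,k+1})-\int\xi\,d\zeta_{v^1}-\sum_{l=2}^k\xi(R_{1,l})\Big)\Big\ra\Big|\le C\Delta(\mu).
\]
\end{theorem}

\begin{remark}
No temperature is excluded, and there is no averaging over $\beta$. The proofs in \cite{BK2,AZ,Ouimet} differentiate the free energy of a perturbed field. We use an entropy bound instead, so no differentiability is required.
\end{remark}

\begin{remark}
Take the GFF on a two-dimensional box of side $N$, normalized as in \cite{Ouimet}, with $\rho$ and $\mu$ uniform. In the bulk, $S_x(q)=2q+O(1)$, so $\lambda_x\approx2$. The theorems then give the maximum $2\log N$ of \cite{BDG} and, for $\beta>2$, the two-overlap distribution $\frac2\beta\delta_0+(1-\frac2\beta)\delta_1$ of \cite{AZ}. For the GREM, $\check S_x$ is the inverse of the concave hull of the variance profile. Then \eqref{eq:FI} and \eqref{eq:zeta} are the formulas of \cite{CCP,BK1}, which are also those of \cite{Ouimet}.
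\end{remark}

\begin{remark}
Our results are first-order statements about Markov fields. The scale-inhomogeneous field of \cite{AO,Ouimet} is in general not Markov, so it is not a special case. Here, several levels of replica symmetry breaking are produced by the geometry of the network, through the shape of $S_x$.
\end{remark}

\section{Consequences of Theorem \ref{thm:max} and Theorem \ref{thm:GG}}\label{sec:cons}

The first consequence holds with no assumption on the networks. For $x,y\in V$, set
\[
\Theta(x,y):=\frac1D\max_{z\in V}\big|G(x,z)\wedge G(x,y)-G(y,z)\wedge G(x,y)\big|\in[0,1].
\]
This quantity vanishes identically when the network is a tree.

\begin{corollary}[Ultrametricity]\label{cor:ultra}
As $T\to\infty$, uniformly over all networks and all $\rho$,
\[
\E\la\Theta(v^1,v^2)\ra\to0,\qquad\text{and hence}\qquad\E\big\la(R_{1,2}\wedge R_{1,3}-R_{2,3})^+\big\ra\to0 .
\]
\end{corollary}

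\begin{proof}
The second claim follows from the first, because
\[
R_{2,3}\ge R_{1,2}\wedge R_{1,3}-\Theta(v^1,v^2).
\]
Suppose that the first claim fails along a sequence with $T\to\infty$, and take self-consistent measures $\mu$. The overlaps, the measures $\zeta_{v^l}$ and $\Theta(v^1,v^2)$ take values in compact metric spaces. Along a subsequence, they converge jointly in law under $\E\la\cdot\ra$. Call the limits $R_{l,l'}$, $\zeta_l$ and $\Theta$. Then $\PP(\Theta>\tau)>0$ for some $\tau>0$.

For $k\ge2$, let $\mathcal F_k$ be generated by $\Theta$ and by $R_{l,l'}$, $\zeta_l$ with $l,l'\le k$. By Theorem \ref{thm:GG} and symmetry, for $l\le k$, the conditional law of $R_{l,k+1}$ given $\mathcal F_k$ is
\begin{equation}\label{eq:limitGG}
\frac1k\Big(\zeta_l+\sum_{l'\le k,\ l'\ne l}\delta_{R_{l,l'}}\Big).
\end{equation}
Likewise, the conditional law of $R_{1,2}$ given $\zeta_1$ is $\zeta_1$.

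We now argue as in Talagrand's positivity principle \cite[Section 12.3]{TalBook}. Fix $\eta>0$, and choose $J=[p,p+\eta]$ such that $\PP(\Theta>\tau,\ R_{1,2}\in J)>0$. Let
\[
A_k:=\{\Theta>\tau\}\cap\{R_{l,l'}\in J\text{ for all }l<l'\le k\}.
\]
On $\{R_{1,2}\in J\}$, we have $\zeta_1(J)>0$ almost surely. By \eqref{eq:limitGG} and a union bound, on $A_k$,
\[
\PP(A_{k+1}\mid\mathcal F_k)\ge1-\frac1k\sum_{l\le k}\zeta_l(J^c)\ge\frac{\zeta_1(J)}k>0 .
\]
Thus $\PP(A_k)>0$ for every $k$.

By the portmanteau theorem, some network of the sequence contains vertices $x_1,\dots,x_k$ with $\Theta(x_1,x_2)>\tau$ and $G(x_l,x_{l'})\in[p',p'+3\eta D]$ for $l\ne l'$, where $p':=(p-\eta)^+D$. Lemma \ref{lem:clique} gives
\[
\|a_{x_1}(p')-a_{x_2}(p')\|\le2\sqrt{(3\eta+1/k)D}.
\]
Since $|f(z)|\le\sqrt D\,\|f\|$ for $f\in\HH$ and $z\in V$, we obtain
\[
\Theta(x_1,x_2)\le3\eta+2\sqrt{3\eta+1/k}.
\]
This is a contradiction for $\eta$ small and $k$ large.
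\end{proof}

The second consequence identifies the limit completely.

\begin{corollary}[Ruelle probability cascades]\label{cor:RPC}
Consider a sequence of networks with $T\to\infty$ and asymptotically optimal measures $\mu$. Suppose that $\zeta_{v^1}$ converges weakly to a deterministic measure $\zeta$, in probability under $\E\la\cdot\ra$. Then $(R_{l,l'})_{l<l'}$ converges in law to the overlap array of the Ruelle probability cascade with order parameter $\zeta$.
\end{corollary}

\begin{proof}
By Theorems \ref{thm:overlap} and \ref{thm:GG}, every subsequential limit satisfies the hypotheses of Theorem \ref{thm:Pan}, and $R_{1,2}$ has law $\zeta$ in the limit.
\end{proof}

\begin{remark}
Suppose that $G$ is invariant under a group acting transitively on $V$, and that $\rho$ is uniform. An example is any finite Cayley graph with invariant conductances and constant killing. Then $\rho$ is self-consistent and $\zeta_x$ does not depend on $x$. Consequently, every subsequential limit is a Ruelle probability cascade. Its order parameter is read off the number of $y$ with $G(x,y)\ge q$, through \eqref{eq:S} and \eqref{eq:zeta}.
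\end{remark}

The third consequence concerns the simple random walk. Let $t_{\rm hit}$ be the largest expected hitting time, and let $t_{\rm cov}$ be the expected cover time from the worst starting vertex. The condition $t_{\rm hit}=o(t_{\rm cov})$ is Aldous' criterion \cite{Aldous} for the concentration of the cover time.

\begin{corollary}[Cover times]\label{cor:cover}
Along any sequence of finite connected graphs with $t_{\rm hit}=o(t_{\rm cov})$, for any roots and any starting vertices,
\[
\frac{\tau_{\rm cov}}{|E|\,\Gamma^2}\longrightarrow1\qquad\text{in }L^1 .
\]
\end{corollary}

\begin{proof}
Integrating Theorem \ref{thm:Zhai} gives
\[
\E\big|\tau_{\rm cov}-|E|M^2\big|\le C|E|\big(\sqrt{R_{\max}}\,M+R_{\max}\big).
\]
In particular, $t_{\rm cov}\le C|E|(M^2+R_{\max})$. The commute time identity gives $|E|R_{\max}\le t_{\rm hit}$. Hence $R_{\max}=o(M^2)$, and $\tau_{\rm cov}/(|E|M^2)\to1$ in $L^1$. Finally, $D\le R_{\max}$ and $|M-\E\max_{x\in V}\phi_x|\le\sqrt D$, so $M/\Gamma\to1$ by Theorem \ref{thm:max}.
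\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Throughout this section, $T\ge1$, $\eps\in(0,1/2]$ and $\mu\in\mathcal M$. We write $F_x$ for $F_x(\mu)$.

\subsection{Lower bound on the free energy}

We use a second moment truncated by a barrier, as is classical on trees \cite{Bramson,LP}. Lemma \ref{lem:convex} replaces the independence of branches after they split.

\begin{proposition}\label{prop:lower}
We have
\[
\E\log Z\ge(1-\eps)\sum_x\mu(x)F_x-\KL(\mu|\rho)-C_\eps\sqrt T .
\]
\end{proposition}

\begin{proof}
Let $\kappa:=1-\eps$ and $\ell_x:=\kappa(\lambda_x\wedge\beta)$. For $q\in[0,D_x]$, define
\[
\chi_x(q):=\int_0^q\ell_x,\qquad u_x(q):=\chi_x(G_x\wedge q),\qquad A_x(q):=\frac12\int_0^q\ell_x^2\le\kappa^2S_x(q).
\]
Write $u_x:=u_x(D_x)$, $L_x:=L(u_x)$ and $d\Q_x:=L_x\,d\PP$. By Lemma \ref{lem:anc}, under $\Q_x$,
\[
\log L(u_x(q))=A_x(q)+B(2A_x(q)),\qquad q\in[0,D_x],
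\]
for a standard Brownian motion $B$. Put $b:=\eps^{-1}\log2$ and
\[
E_x:=\big\{\log L(u_x(q))\le A_x(q)/\kappa+b\ \text{ for all }q\in[0,D_x]\big\}.
\]
On $E_x^c$, the path $B$ crosses the line $t\mapsto b+\eps t/2$. This has probability $e^{-\eps b}=1/2$, so $\Q_x(E_x)\ge1/2$. Define
\[
W:=\sum_x\mu(x)\frac{L_x\one_{E_x}}{\Q_x(E_x)},\qquad\text{so that }\ \E W=1 .
\]

\smallskip\noindent\textbf{Step 1: the second moment.}
Fix $x,y$ and let $q:=G(x,y)$. By Lemma \ref{lem:anc}, $L_y=L(u_y(q))\,L(u_y-u_y(q))$. On $E_y$, the first factor is at most $e^{b+\kappa S_y(q)}$. Since $\ell_x$ and $\ell_y$ are non-decreasing, Lemma \ref{lem:convex} gives
\[
\E\big[L_x\,L(u_y-u_y(q))\big]=\exp\big((u_x,\,u_y-u_y(q))\big)\le1 .
\]
Therefore
\[
\E W^2\le4e^b\sum_y\mu(y)\sum_x\mu(x)\,U_y(x)^{-\kappa},\qquad U_y(x):=\mu\{z:G(z,y)\ge G(x,y)\}.
\]
We have $\mu\{x:U_y(x)\le t\}\le t$ for all $t$. Hence the inner sum is at most $\int_0^1t^{-\kappa}dt=1/\eps$, and
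\[
0\le\E[W\log W]\le\log\E W^2\le C/\eps .
\]
The variable $\log Z$ is a $\sqrt T$-Lipschitz function of a standard Gaussian vector. Gaussian concentration and the entropy inequality give
\begin{equation}\label{eq:transfer}
\E[W\log Z]-\E\log Z\le\sqrt{2T\,\E[W\log W]}\le C_\eps\sqrt T .
\end{equation}

\smallskip\noindent\textbf{Step 2: the variational principle.}
On $\{W>0\}$, let $\pi(x):=\mu(x)L_x\one_{E_x}/(\Q_x(E_x)W)$. This is a probability measure on $V$, so
\[
\log Z\ge\sum_x\pi(x)\beta\phi_x-\KL(\pi|\rho).
\]
Multiply by $W$ and take expectations. Using $\E[W\log W]\ge0$ and $\Q_x(E_x)\ge1/2$, we obtain
\[
\E[W\log Z]\ge\sum_x\mu(x)\,\E_{\Q_x}\big[\beta\phi_x-\log L_x\,\big|\,E_x\big]-\KL(\mu|\rho)-\log2 .
\]
Under $\Q_x$, the variable $\beta\phi_x-\log L_x$ is Gaussian. Its variance is $\int_0^{D_x}(\beta-\ell_x)^2\le T$, and its mean is
\[
\int_0^{D_x}\big(\beta\ell_x-\ell_x^2/2\big)\ge\kappa F_x .
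\]
Conditioning on $E_x$ changes the mean by at most $2\sqrt T$. Together with \eqref{eq:transfer}, this proves the proposition.
\end{proof}

\subsection{Upper bound on the free energy}

Define
\begin{equation}\label{eq:w}
w_x:=\chi^*_x(G_x),\qquad\text{where }\ \chi^*_x(q):=\int_0^q\lambda_x\wedge\beta .
\end{equation}
We prove a bound that holds at all vertices simultaneously. It will also be used for the Ghirlanda-Guerra identities.

\begin{proposition}\label{prop:upper}
There are deterministic vectors $\hat w_x\in\HH$ and a random variable $Y\ge0$ with $\E Y\le C_\eps\sqrt T$ such that, for all $x\in V$,
\begin{align}
\beta\phi_x&\le\log L(\hat w_x)+(1+4\eps)F_x+Y,\label{eq:up1}\\
\|\hat w_x-w_x\|&\le2\eps\sqrt T+C.\label{eq:up2}
\end{align}
In particular,
\begin{equation}\label{eq:up3}
\E\log Z\le\log\sum_x\rho(x)e^{(1+4\eps)F_x}+C_\eps\sqrt T .
\end{equation}
\end{proposition}

\begin{proof}
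Inequality \eqref{eq:up3} follows from \eqref{eq:up1}, Jensen's inequality and $\E L(\hat w_x)=1$. We prove \eqref{eq:up1} and \eqref{eq:up2} by chaining along the ancestors.

Let $\theta:=1+\eps$. Let $n\ge0$ be the largest integer with $\beta\theta^{-n}\ge D^{-1/2}$, and put $t_i:=\beta\theta^{i-n}$ for $0\le i\le n$. Thus $\theta^i\le t_i\sqrt D\le\theta^{i+1}$. Set
\[
c_i:=\frac1{t_i}-\frac1{t_{i+1}}\quad(i<n),\qquad c_n:=\frac1\beta,\qquad\text{so that }\ \sum_{i=l}^nc_i=\frac1{t_l}.
\]

\smallskip\noindent\textbf{Step 1: the exact chain.}
Fix $x$, and recall the function $\Psi_x$ of Lemma \ref{lem:Psi}. For $0\le i<n$, choose $q_i=q_i(x)$ with
\[
\Psi_x(t_i)=S_x(q_i)+t_i^2r_i/2,\qquad r_i:=D_x-q_i .
\]
Put $q_{-1}:=0$ and $q_n:=D_x$. By Lemma \ref{lem:Psi}, the levels $q_i$ are non-decreasing. Since $\Psi_x$ is non-decreasing and $c_i=\int_{t_i}^{t_{i+1}}t^{-2}dt$, the same lemma gives
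\begin{equation}\label{eq:Riemann}
\sum_{i<n}c_i\Psi_x(t_i)\le F_x/\beta .
\end{equation}
Define
\[
w_{x,i}:=\sum_{l=0}^it_l\big(a_x(q_l)-a_x(q_{l-1})\big),\qquad0\le i\le n .
\]
The increments are orthogonal by Lemma \ref{lem:anc}. Summation by parts, together with $t_{i+1}-t_i=\theta c_it_i^2$, yields
\[
\sum_{i\le n}c_i\|w_{x,i}\|^2=\sum_{l\le n}t_l(q_l-q_{l-1})=t_0D_x+\theta\sum_{i<n}c_it_i^2r_i .
\]
By \eqref{eq:Riemann}, we conclude that
\begin{equation}\label{eq:exact}
\frac12\sum_{i\le n}c_i\|w_{x,i}\|^2+\sum_{i<n}c_iS_x(q_i)\le\sqrt D+\theta\,\frac{F_x}\beta,\qquad\sum_{i<n}t_ir_i\le C_\eps\frac{F_x}\beta .
\end{equation}
The second bound uses $c_it_i^2=(\eps/\theta)t_i$.

\smallskip\noindent\textbf{Step 2: labels and nets.}
For $l<n$, let $h_l:=4^{-l}D$. Attach three numbers to $x$:
\begin{itemize}
\item $\hat q_l$, the largest multiple of $h_l$ that is at most $q_l(x)$;
\item $s_l$, the smallest positive multiple of $h_l$ with $D_x\le\hat q_l+s_l$;
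\item $\hat S_l:=\lceil S_x(q_l(x))\rceil$.
\end{itemize}
Then $s_l\le r_l+2h_l$. Also $\hat S_l\le4^{l+1}$, because $S_x(q_l)\le\Psi_x(t_l)\le t_l^2D/2$. The \emph{$i$-label} of $x$ is the sequence $(\hat q_l,s_l,\hat S_l)_{l\le i}$. There are at most $e^{C(i+1)^2}$ possible $i$-labels.

Let $\delta\in(0,\eps^2/2]$ be a power of $\eps$, to be fixed in Step 4, and let $\delta_i:=\delta/(i+1)^2$. Call two vertices $x,x'$ with the same $i$-label \emph{$i$-close} if
\[
\|a_x(\hat q_l)-a_{x'}(\hat q_l)\|\le\delta_i\sqrt{s_l}\qquad\text{for all }l\le i .
\]
Among the vertices with a given $i$-label, choose a maximal set $\mathcal N$ in which no two distinct vertices are $i$-close.

Fix $y\in V$. If $z\in\mathcal N$ and $G(z,y)\ge q_i(z)$, then $G(z,y)\ge\hat q_l$ and $D_z\le\hat q_l+s_l$ for every $l\le i$. Apply Lemma \ref{lem:cover} once for each $l\le i$ and intersect the resulting partitions. Each class contains at most one such $z$, so there are at most $\exp(C(i+1)\delta_i^{-9})$ of them. It follows that
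\[
\sum_{z\in\mathcal N}e^{-\hat S_i}\le\sum_{z\in\mathcal N}\mu\{y:G(z,y)\ge q_i(z)\}\le\exp\big(C(i+1)\delta_i^{-9}\big).
\]
Let $\mathcal N_i$ be the union of these sets over all $i$-labels. Then
\begin{equation}\label{eq:count}
\sum_{z\in\mathcal N_i}e^{-\hat S_i(z)}\le\exp\big(C\delta^{-9}(i+1)^{19}\big).
\end{equation}
By maximality, there is a map $\Pi_i:V\to\mathcal N_i$ such that $\Pi_i(x)$ has the same $i$-label as $x$ and is $i$-close to $x$.

\smallskip\noindent\textbf{Step 3: the approximate chain.}
Put $x_n:=x$, and $x_i:=\Pi_i(x_{i+1})$ for $i=n-1,\dots,0$. By induction, $x_i$ has the same $i$-label as $x$. Define
\[
\pi_{-1}:=0,\qquad\pi_l:=a_{x_l}(\hat q_l)\quad(0\le l<n),\qquad\pi_n:=G_x,
\]
and
\[
\hat w_{x,i}:=\sum_{l=0}^it_l(\pi_l-\pi_{l-1}).
\]
Then $\sum_{i\le n}c_i\hat w_{x,i}=G_x$. For $i<n$, the vector $\hat w_{x,i}$ depends on $x$ only through $z=x_i\in\mathcal N_i$, and we denote it by $\hat w^{z,i}$. Set
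\[
Y_i:=\log^+\sum_{z\in\mathcal N_i}e^{-\hat S_i(z)}L(\hat w^{z,i}).
\]
By \eqref{eq:count} and Jensen's inequality, $\E Y_i\le C\delta^{-9}(i+1)^{19}$. For every $x$ and $i<n$,
\[
g(\hat w_{x,i})\le\tfrac12\|\hat w_{x,i}\|^2+S_x(q_i)+1+Y_i .
\]
Take $\hat w_x:=\hat w_{x,n}$. Since $\phi_x=\sum_{i\le n}c_i\,g(\hat w_{x,i})$, we obtain
\begin{equation}\label{eq:chain}
\phi_x\le\frac{\log L(\hat w_x)}\beta+\frac12\sum_{i\le n}c_i\|\hat w_{x,i}\|^2+\sum_{i<n}c_iS_x(q_i)+\sum_{i<n}c_i(1+Y_i).
\end{equation}
The last sum does not depend on $x$. As $c_i\le\theta^{-i}\sqrt D$, its expectation is at most $C_\eps\delta^{-9}\sqrt D$.

\smallskip\noindent\textbf{Step 4: the approximation error.}
Let $e_l:=\pi_l-a_x(q_l)$, so that $e_{-1}=e_n=0$. For $l\le j<n$, the vertices $x_j$ and $x_{j+1}$ are $j$-close. Also $\|a_x(q_l)-a_x(\hat q_l)\|^2\le h_l$. Hence, for $0\le l<n$,
\begin{equation}\label{eq:el}
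\|e_l\|\le\sum_{j\ge l}\delta_j\sqrt{s_l}+\sqrt{h_l}\le2\delta\sqrt{r_l}+4\sqrt{h_l}.
\end{equation}
Summation by parts gives $\hat w_{x,i}-w_{x,i}=t_ie_i-\eps\sum_{l<i}t_le_l$. Therefore
\[
\|\hat w_{x,i}-w_{x,i}\|\le d_i:=\sum_{l\le i}t_l\|e_l\| .
\]
By the Cauchy-Schwarz inequality, $d_i^2\le C_\eps\sum_{l\le i}\theta^{(i-l)/2}t_l^2\|e_l\|^2$. Moreover, $c_i\le\theta^{-(i-l)}/t_l$. With \eqref{eq:el} and \eqref{eq:exact}, this gives
\[
\sum_{i\le n}c_id_i^2\le C_\eps\sum_{l<n}t_l\|e_l\|^2\le C_\eps\Big(\delta^2\frac{F_x}\beta+\sqrt D\Big),
\]
where $C_\eps$ does not depend on $\delta$. Next,
\[
\|\hat w_{x,i}\|^2\le\theta\|w_{x,i}\|^2+(1+1/\eps)\,d_i^2 .
\]
Take $\delta:=\eps^{C}$ with $C$ large. By \eqref{eq:exact}, the second and third terms on the right of \eqref{eq:chain} then add up to at most
\[
(\theta^2+\eps)\frac{F_x}\beta+C_\eps\sqrt D\le(1+4\eps)\frac{F_x}\beta+C_\eps\sqrt D .
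\]
Multiplying \eqref{eq:chain} by $\beta$ proves \eqref{eq:up1}.

It remains to prove \eqref{eq:up2}. We have $\sum_{l<n}t_l\le\beta/\eps$ and $t_l\sqrt{h_l}\le\theta^{l+1}2^{-l}$ with $\theta\le3/2$. So \eqref{eq:el} gives
\[
d_n\le2\delta\sqrt T/\eps+C\le\eps\sqrt T+C .
\]
By Lemma \ref{lem:Psi}, the function $\lambda_x\wedge\beta$ lies in $[t_{l-1},t_l]$ on $(q_{l-1},q_l)$ for $l\ge1$, and in $[0,t_0]$ on $(0,q_0)$. By Lemma \ref{lem:anc},
\[
\|w_{x,n}-w_x\|\le\sqrt D\,\max\{\eps\beta,t_0\}\le\eps\sqrt T+2 .
\]
Adding the last two bounds proves \eqref{eq:up2}.
\end{proof}

\subsection{Computation of the free energy and of the maximum}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Since $F_x\le T/2$, taking the infimum over $\mu$ in \eqref{eq:up3} gives
\[
\E\log Z\le\cP_*+2\eps T+C_\eps\sqrt T .
\]
If $\mu$ is self-consistent, then Proposition \ref{prop:lower} and Lemma \ref{lem:fixed} give
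\[
\E\log Z\ge\cP(\mu)-\eps T-C_\eps\sqrt T\ge\cP_*-\eps T-C_\eps\sqrt T .
\]
Both claims follow on taking $\eps=T^{-c}/2$ with $c$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $\rho$ be uniform, and write $M:=\E\max_{x\in V}\phi_x$. Then
\[
\beta M-\log|V|\le\E\log Z\le\beta M .
\]
Use $F_x\le\beta I_x$ in \eqref{eq:up3}, divide by $\beta$, let $\beta\to\infty$, and take the infimum over $\mu$. This gives
\begin{equation}\label{eq:Mup}
M\le(1+4\eps)\Gamma+C_\eps\sqrt D .
\end{equation}

For the converse, let $\mu$ be self-consistent at inverse temperature $\beta$. We have $\KL(\mu|\rho)\le\log|V|$ and $\cP(\mu)\ge\max_xF_x(\mu)-\log|V|$. By Proposition \ref{prop:lower} and Lemma \ref{lem:fixed},
\begin{equation}\label{eq:Mlow}
\beta M\ge(1-\eps)\max_xF_x(\mu)-2\log|V|-C_\eps\beta\sqrt D .
\end{equation}
Let $\mu':=(\mu+\rho)/2$, and let $\Psi'_x$ be the function of Lemma \ref{lem:Psi} for $\mu'$. Then
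\[
\Psi_x'(t)\le\Psi_x(t)+\min\{\log2,\,t^2D/2\}\qquad\text{and}\qquad\Psi_x'(t)\le\log(2|V|).
\]
Integrate the first bound against $t^{-2}dt$ on $(0,\beta)$ and the second on $(\beta,\infty)$. By Lemma \ref{lem:Psi},
\[
\Gamma\le\max_xI_x(\mu')\le\frac1\beta\max_xF_x(\mu)+2\sqrt D+\frac{\log(2|V|)}\beta .
\]
Insert this in \eqref{eq:Mlow} and let $\beta\to\infty$. We get $M\ge(1-\eps)\Gamma-C_\eps\sqrt D$. In this bound and in \eqref{eq:Mup}, take $\eps=\frac12(1+\Gamma/\sqrt D)^{-c}$ with $c$ small enough.
\end{proof}

\subsection{Proof of the approximate extended Ghirlanda-Guerra identities}

We first prove a concentration result. It says that, seen from a sample $v^1=x$ of the Gibbs measure, the field looks like a free field shifted by $w_x$.

\begin{lemma}\label{lem:conc}
Let $(f_x)_{x\in V}$ be deterministic elements of $\HH$ with $\|f_x\|\le1$. Then
\[
\E\big\la\,|g(f_{v^1})-(f_{v^1},w_{v^1})|\,\big\ra\le C\Delta(\mu)\sqrt T .
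\]
\end{lemma}

\begin{proof}
We compare two laws for the pair $(g,x)$:
\[
\Q:=\frac{\rho(x)e^{\beta\phi_x}}Z\,d\PP,\qquad\hat\Q:=\rho(x)e^{F_x-\cP(\mu)}L(\hat w_x)\,d\PP .
\]
The first is the law of $(g,v^1)$. By \eqref{eq:up1} and Theorem \ref{thm:free},
\begin{align*}
\KL(\Q|\hat\Q)&=\E\big\la\beta\phi_{v^1}-\log L(\hat w_{v^1})-F_{v^1}\big\ra+\cP(\mu)-\E\log Z\\
&\le2\eps T+C_\eps\sqrt T+CT^{1-c}+\cP(\mu)-\cP_* .
\end{align*}
Let $X:=g(f_x)-(f_x,\hat w_x)$. Under $\hat\Q$ and given $x$, it is a centered Gaussian variable with variance at most $1$. Hence $\E_{\hat\Q}\,e^{X^2/4}\le\sqrt2$, and the entropy inequality gives
\[
\E_\Q X^2\le4\,\KL(\Q|\hat\Q)+2 .
\]
By \eqref{eq:up2}, replacing $\hat w_x$ with $w_x$ changes $X$ by at most $2\eps\sqrt T+C$. Take $\eps$ to be a small negative power of $T$, divided by $2$. The lemma follows, provided that the constant $c$ in \eqref{eq:Delta} is small enough.
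\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:overlap} and \ref{thm:GG}]
We may assume that $\xi(0)=0$. Let
\[
f_x:=\sqrt D\,\xi(G_x/D)\in\HH .
\]
By Lemma \ref{lem:anc}, $\|f_x\|^2=D^{-1}\int_0^{D_x}\xi'(q/D)^2dq\le1$. By the same lemma, \eqref{eq:zeta} and \eqref{eq:w},
\begin{align*}
(f_x,w_x)&=\frac1{\sqrt D}\int_0^{D_x}\xi'(q/D)\,(\lambda_x(q)\wedge\beta)\,dq\\
&=\sqrt T\int_0^{D_x/D}\xi'(r)\,\zeta_x([0,r])\,dr=\sqrt T\Big(\xi(D_x/D)-\int\xi\,d\zeta_x\Big).
\end{align*}
Write $\Phi$ for $\Phi(v^1,\dots,v^k)$. Lemma \ref{lem:conc} gives
\begin{equation}\label{eq:GG1}
\Big|\frac{\E\la\Phi\,g(f_{v^1})\ra}{\sqrt T}-\E\Big\la\Phi\Big(\xi(R_{1,1})-\int\xi\,d\zeta_{v^1}\Big)\Big\ra\Big|\le C\Delta(\mu).
\end{equation}
On the other hand, $\E[g(f_x)\phi_y]=f_x(y)=\sqrt D\,\xi(G(x,y)/D)$. Gaussian integration by parts therefore gives the exact identity
\begin{equation}\label{eq:GG2}
\frac{\E\la\Phi\,g(f_{v^1})\ra}{\sqrt T}=\E\Big\la\Phi\Big(\sum_{l=1}^k\xi(R_{1,l})-k\,\xi(R_{1,k+1})\Big)\Big\ra .
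\end{equation}
Substituting \eqref{eq:GG2} in \eqref{eq:GG1}, the terms $\xi(R_{1,1})$ cancel. This proves Theorem \ref{thm:GG}, and the case $k=1$ is Theorem \ref{thm:overlap}.
\end{proof}

\appendix

\section{Covariance estimates}\label{app:cov}

All statements in this appendix are deterministic and hold on every network. See \cite{DMS} for the classical relations between potential matrices and ultrametric matrices. The first lemma is standard potential theory.

\begin{lemma}\label{lem:anc}
Let $x\in V$ and $q\in[0,D_x]$. There is a probability measure $\nu_x^q$ on the cable system, supported on $\{G_x=q\}$, such that
\begin{equation}\label{eq:nu}
(a_x(q),f)=\int f\,d\nu_x^q,\qquad f\in\HH .
\end{equation}
Consequently, $(a_x(p),a_x(q))=p\wedge q$. Moreover, for continuous piecewise $C^1$ functions $\chi,\tilde\chi$ that vanish at $0$,
\begin{equation}\label{eq:coarea}
\big(\chi(G_x),\tilde\chi(G_x)\big)=\int_0^{D_x}\chi'\tilde\chi' .
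\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $q$ is not the value of $G_x$ at a vertex. Then $\{G_x=q\}$ is a finite set of interior points of edges. Let $\nu_x^q$ give mass $|G_x'|$ to each of them. The total mass is the current that leaves $\{G_x>q\}$, which is $1$. Integrate $\int_{\{G_x<q\}}G_x'f'$ by parts on each edge. The terms at the vertices vanish, by Kirchhoff's law and $f(o)=0$, and \eqref{eq:nu} remains. The other values of $q$ follow by taking weak limits, since $q\mapsto a_x(q)$ is continuous in $\HH$.

Taking $f=a_x(p)$ gives $(a_x(p),a_x(q))=p\wedge q$. In particular, $\int_{\{G_x<q\}}(G_x')^2=q$ for all $q$. So $G_x$ maps the measure with density $(G_x')^2$ to the Lebesgue measure on $[0,D_x]$. This gives \eqref{eq:coarea}.
\end{proof}

The next lemma says that, in convex directions, a network is no more correlated than a tree.

\begin{lemma}\label{lem:convex}
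Let $x,y\in V$. Let $\chi$ and $\tilde\chi$ be convex, non-decreasing and piecewise linear, with $\chi(0)=0$ and $\tilde\chi=0$ on $[0,G(x,y)]$. Then
\[
\big(\chi(G_x),\tilde\chi(G_y)\big)\le0 .
\]
\end{lemma}

\begin{proof}
By linearity, we may take $\chi(t)=(t-p)^+$ and $\tilde\chi(t)=(t-q)^+$, with $p\in[0,D_x]$ and $q\in[G(x,y),D_y]$. By \eqref{eq:nu},
\[
(a_x(p),a_y(q))=\int(G_y\wedge q)\,d\nu_x^p\le\int G_y\,d\nu_x^p=(a_x(p),G_y).
\]
Also $(G_x,a_y(q))=G(x,y)\wedge q=(G_x,G_y)$. Hence
\[
(G_x-a_x(p),\,G_y-a_y(q))=(a_x(p),a_y(q))-(a_x(p),G_y)\le0 .\qedhere
\]
\end{proof}

Many vertices with almost equal mutual covariances must have almost the same ancestor.

\begin{lemma}\label{lem:clique}
Let $k\ge2$ and $p,\eta,s\ge0$. Let $x_1,\dots,x_k\in V$ satisfy $D_{x_i}\le p+s$ for all $i$, and $G(x_i,x_j)\in[p,p+\eta]$ for $i\ne j$. Then
\[
\|a_{x_i}(p)-a_{x_j}(p)\|\le2\sqrt{\eta+s/k}\qquad\text{for all }i,j .
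\]
\end{lemma}

\begin{proof}
Let $\bar G:=\frac1k\sum_jG_{x_j}$. For all $i$ and $j$, we have $(a_{x_i}(p),G_{x_j})=G(x_i,x_j)\wedge p=p$. Therefore
\[
\|a_{x_i}(p)-\bar G\|^2=\|\bar G\|^2-p\le\eta+s/k .\qedhere
\]
\end{proof}

Closeness of ancestors passes to lower levels.

\begin{lemma}\label{lem:mono}
Let $x,x'\in V$ and $0\le q\le p\le G(x,x')$. Suppose that $D_x,D_{x'}\le q+s$. Then
\[
\|a_x(q)-a_{x'}(q)\|^2\le2\sqrt{2s}\,\|a_x(p)-a_{x'}(p)\| .
\]
\end{lemma}

\begin{proof}
Let $u:=a_x(p)-a_{x'}(p)$ and $f:=G_x-a_x(q)$. Then $u(x)=0$ and $0\le f\le s$. By \eqref{eq:nu} and the product rule,
\[
-\int u^2\,d\nu_x^q=(f,u^2)=2(fu,u)-2\int f\,(u')^2 .
\]
We have $u\ge0$ on $\{G_x=p\}$ and $u\le0$ on $\{G_{x'}=p\}$. Hence
\[
(fu,u)=\int fu\,d\nu_x^p-\int fu\,d\nu_{x'}^p\ge0 .
\]
It follows that $\int u^2\,d\nu_x^q\le2s\|u\|^2$. By symmetry, the same bound holds for $\nu_{x'}^q$.

The function $\tilde u:=a_x(q)-a_{x'}(q)$ satisfies $|\tilde u|\le|u|$ pointwise. Therefore
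\[
\|\tilde u\|^2=\int\tilde u\,d\nu_x^q-\int\tilde u\,d\nu_{x'}^q\le2\sqrt{2s}\,\|u\| .\qedhere
\]
\end{proof}

We can now prove the main geometric fact. On a tree, all $x$ with $G(x,y)\ge q$ have the same ancestor at level $q$. On a general network, this remains true up to a bounded multiplicity, at every scale $s$.

\begin{lemma}\label{lem:cover}
Let $y\in V$, $q\ge0$, $s>0$ and $\delta\in(0,1]$. The set
\[
A:=\{x\in V:\ G(x,y)\ge q,\ D_x\le q+s\}
\]
can be partitioned into at most $\exp(C\delta^{-9})$ classes so that $\|a_x(q)-a_{x'}(q)\|\le\delta\sqrt s$ whenever $x$ and $x'$ are in the same class.
\end{lemma}

\begin{proof}
Let $k:=\lceil1600\,\delta^{-4}\rceil$ and $K:=(2k)^{2k^2}$, so that $K\le\exp(C\delta^{-9})$. We show that any $K$ points of $A$ include two with
\begin{equation}\label{eq:close}
\|a_x(q)-a_{x'}(q)\|^2\le\delta^2s/4 .
\end{equation}
The lemma then follows by taking a maximal set in which no two points satisfy \eqref{eq:close}.

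For $x_1,\dots,x_j\in A$, the function $\frac1j\sum_iG_{x_i}$ is non-negative, vanishes at $o$, and is harmonic at all vertices other than $o,x_1,\dots,x_j$. Its value at $y$ is at least $q$. By the maximum principle,
\begin{equation}\label{eq:maxpr}
\max_{i'\le j}\ \frac1j\sum_{i\le j}G(x_i,x_{i'})\ge q .
\end{equation}
With $j=2$, this gives $G(x,x')\ge q-s$ for all $x,x'\in A$. Thus $G(x,x')\in[(q-s)^+,q+s]$.

Cover this range by at most $2k$ consecutive intervals of length $s/k$. Color each pair of points by an interval that contains its covariance. By Ramsey's theorem, any $K$ points of $A$ include $x_1,\dots,x_k$ such that
\[
G(x_i,x_j)\in[p,p+s/k]\quad\text{for }i\ne j,\qquad\text{for some }p\ge(q-s)^+ .
\]
Since $D_{x_i}\le p+2s$, Lemma \ref{lem:clique} and \eqref{eq:maxpr} give
\[
\|a_{x_1}(p)-a_{x_2}(p)\|^2\le12s/k\qquad\text{and}\qquad q\le p+3s/k .
\]
If $p\le q$, then $\|a_{x_i}(q)-a_{x_i}(p)\|^2=q-p\le3s/k$, and so $\|a_{x_1}(q)-a_{x_2}(q)\|^2\le48s/k$. If $p>q$, then Lemma \ref{lem:mono} gives $\|a_{x_1}(q)-a_{x_2}(q)\|^2\le10s/\sqrt k$. In both cases \eqref{eq:close} holds.
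\end{proof}

\section{Technical lemmas}\label{app:tech}

\begin{lemma}\label{lem:Psi}
For $\mu\in\mathcal M$, $x\in V$ and $t>0$, let
\[
\Psi_x(t):=\min_{q\in[0,D_x]}\Big\{S_x(q)+\frac{t^2}2(D_x-q)\Big\}.
\]
Then $\Psi_x(t)=\frac12\int_0^{D_x}(\lambda_x\wedge t)^2$. If $q$ attains the minimum, then $\lambda_x\le t$ on $[0,q)$ and $\lambda_x\ge t$ on $[q,D_x)$. Moreover,
\[
F_x(\mu)=\beta\int_0^\beta\frac{\Psi_x(t)}{t^2}\,dt,\qquad I_x(\mu)=\int_0^\infty\frac{\Psi_x(t)}{t^2}\,dt .
\]
\end{lemma}

\begin{proof}
The minimum exists because $S_x$ is lower semicontinuous. An affine function lies below $S_x$ if and only if it lies below $\check S_x$. So replacing $S_x$ by $\check S_x$ does not change the minimum, and every minimizer remains a minimizer. The first two claims follow, since
\[
\check S_x(q)+\frac{t^2}2(D_x-q)=\frac12\int_0^q\lambda_x^2+\frac12\int_q^{D_x}t^2
\]
and $\lambda_x$ is non-decreasing. The last claim follows from Fubini's theorem and the identity
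\[
\int_0^\beta\frac{(a\wedge t)^2}{2t^2}\,dt=a\wedge\beta-\frac{(a\wedge\beta)^2}{2\beta},\qquad a\ge0,
\]
together with its limit as $\beta\to\infty$.
\end{proof}

The last lemma is a positive-temperature analogue of the equalizing measures used in the theory of majorizing measures \cite{Bednorz}.

\begin{lemma}\label{lem:fixed}
A self-consistent measure exists. Every self-consistent $\mu$ satisfies
\[
\cP(\mu)=\sum_x\mu(x)F_x(\mu)-\KL(\mu|\rho).
\]
\end{lemma}

\begin{proof}
The minimum that defines $\Psi_x(t)$ may be restricted to the finite set $\{0\}\cup\{G(x,y):y\in V\}$. Hence $\Psi_x(t)$ is continuous in $\mu\in\mathcal M$. Since $\Psi_x(t)\le t^2D/2$, Lemma \ref{lem:Psi} and dominated convergence show that $F_x$ is continuous too.

As $0\le F_x\le T/2$, the map $\mu\mapsto(\rho(x)e^{F_x(\mu)-\cP(\mu)})_{x\in V}$ sends the compact convex set $\{\mu\in\mathcal M:\mu\ge e^{-T/2}\rho\}$ into itself. Brouwer's theorem gives a fixed point. The identity follows by averaging $\log(\mu(x)/\rho(x))=F_x(\mu)-\cP(\mu)$ over $\mu$.
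\end{proof}

\end{document}
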